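\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amscd}
\usepackage[margin=28mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\Sp}{\operatorname{Spec}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\sO}{\mathcal O}
\newcommand{\sN}{\mathcal N}
\newcommand{\sE}{\mathcal E}
\newcommand{\sU}{\mathcal U}
\newcommand{\sV}{\mathcal V}
\newcommand{\tN}{\widetilde{\mathcal N}}
\newcommand{\fG}{\mathfrak G}
\newcommand{\tG}{\widetilde{\mathfrak G}}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fn}{\mathfrak n}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fm}{\mathfrak m}
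\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}

\begin{document}
\title[Subregular singularities in all characteristics]
{Grothendieck's conjecture on subregular singularities in all characteristics
and the nonlinear forms of Springer's resolution}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Brieskorn proved \cite{Br70}, following a conjecture of Grothendieck, that a
complex simple group of type $A$, $D$ or $E$ contains the rational double point
(RDP) of the same type together with all its deformations. The RDP is the
singularity of the unipotent variety along the subregular orbit. On a transverse
slice the adjoint quotient is a miniversal deformation, and Grothendieck's
resolution is a simultaneous resolution. Artin \cite{Ar74} constructed
simultaneous resolutions in every characteristic, and Shepherd-Barron \cite{SB21}
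showed that the cover of the base that they require is always Galois, with the Weyl
group $W$ as Galois group. Their constructions do not involve the simple group, and
there is an evident obstacle to involving it. In characteristics $2,3$ and $5$ the
Dynkin diagram does not determine the RDP \cite{Ar77}. For example, in
characteristic $2$ there are five RDPs of type $E_8$, and there is only one
unipotent variety.

We prove that every RDP comes from the group nevertheless. What has to vary is the
variety on which the group acts.

Let $k$ be an algebraically closed field. Let $\Lambda$ be $k$ in characteristic
zero and the ring of Witt vectors of $k$ otherwise. Let $G\supset B=TU$ be a split
adjoint simple group of type $ADE$ and a Borel subgroup.

\begin{theorem}[= Theorems \ref{smooth} and \ref{versal}]\label{intro1}
Let $X_s$ be any RDP over $k$ of the same type as $G$, let $X\to S$ be its
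miniversal deformation over $\Lambda$ and let $R\to S$ be its Weyl group cover.
There is a commutative square of $G$-schemes
\[
\begin{CD}
\tG=G\times^B\fB @>>> \fG\\
@VVV @VV{\chi}V\\
R @>>> S
\end{CD}
\]
with the following properties.
\begin{enumerate}
\item $\fG$ is affine and is smooth over $\Lambda$, and $\chi$ is flat of finite
type. Moreover $\sO(S)=\sO(\fG)^G$ and $R$ is the fixed scheme $\fG^T$.
\item $\fB$ is an affine space over $R$ and the square is a simultaneous
resolution of $\chi$.
\item The closed fibre $\sN$ of $\chi$ is a normal local complete intersection
with finitely many orbits. Its singular locus is the closure of a single orbit
$O$, of codimension $2$.
\item The restriction of the square to any slice transverse to $O$ is isomorphic
to Artin's simultaneous resolution of $X\to S$.
\end{enumerate}
\end{theorem}

In general $\fG$ is neither a group nor a Lie algebra, but it is given by a
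formula. Let $x_\gamma$ be an equation for the divisor in $R$ that is fixed by the
reflexion in the root $\gamma$. Let $e_\gamma^{(n)}$ be the divided powers of the
root vector, acting on functions on $G$ by right translation. Then
\[
\sO(\fG)=\bigl\{\phi\in\sO(G/T\times R)^W \bigm|
e_\gamma^{(n)}\phi\ \text{is divisible by}\ x_\gamma^n\
\text{for all}\ \gamma,n\bigr\}.
\]

The varieties $\sN$ that arise have a description that does not mention surfaces.
Put $\fn=\operatorname{Lie}U$. A \emph{form} of $\fn$ is an action of $B$ on
$\fn$, not necessarily linear, which agrees with the adjoint action on $T$, fixes
the origin and induces the adjoint action on the tangent space there. For a form
$\fu$ the variety $G\times^B\fu$ is a nonlinear version of Springer's resolution.
We write $\sN(\fu)$ for the spectrum of its ring of global functions.

\begin{theorem}[= Theorem \ref{bijection}]\label{intro2}
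Taking the subregular singularity of $\sN(\fu)$ is a bijection from the
isomorphism classes of forms of $\fn$, modulo automorphisms of the Dynkin diagram,
to the isomorphism classes of RDPs over $k$ of the type of $G$.
\end{theorem}

So $E_8$ has exactly $5$, $3$ and $2$ forms in characteristics $2$, $3$ and $5$.
Two forms are familiar, namely $\fn$ and $U$. In good characteristic the theorem
says that every form is linear; thus Springer's isomorphism $U\cong\fn$ is an
instance of the tautness of RDPs. In bad characteristic $\fn$ and $U$ lie at
opposite ends of Artin's list. For the form $U$ we obtain Grothendieck's statement
about the group itself, with no condition on the characteristic.

\begin{corollary}[= Corollary \ref{group}]
Let $H$ be a reductive group over $k$ with smooth centre whose derived group is
simply connected of type $ADE$. On a slice transverse to the subregular unipotent
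class, the adjoint quotient of $H$ is a versal deformation of an RDP. This RDP is
the one whose Tjurina number is smallest for its type.
\end{corollary}

We now describe earlier work, and the sources of the methods used here.
Brieskorn's theorem was extended to large characteristic by Slodowy \cite{Sl80},
to good characteristic by Shepherd-Barron \cite{SB01} and to mixed characteristic,
at good primes, by Kountouridis \cite{Ko}. In bad characteristic Grojnowski and
Shepherd-Barron \cite{GS21} identified the unipotent singularity of $E_8$, by
placing it on a del Pezzo surface. The introduction to \cite{SB21} points out that
in characteristic $2$ some $E_8$ singularities lie neither on the unipotent
variety nor on a del Pezzo surface. Versions of Springer's resolution attached to
an elliptic curve or another one-dimensional group are studied in \cite{BN15},
\cite{GS21} and \cite{De}. We do not use them.

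We start from the surface. Its minimal resolution $X'_s$ carries a natural
$B$-bundle, as in Friedman and Morgan \cite{FM02} and Chen and Leung \cite{CL14}.
If $X'_s$ were a slice in Springer's resolution then the associated bundle with
fibre $\fn$ would have a tautological section. When one tries to build this
section, one root at a time, there is at each root an obstruction in a
one-dimensional space. The main observation is that this obstruction can always be
absorbed by adding a nonlinear term to the action of $B$. This is Theorem
\ref{exist}. The rest of the paper shows that the resulting $B$-scheme has the
geometry of a Borel subalgebra.

The formula for $\sO(\fG)$ is modelled on the restriction theorem of Khoroshkin,
Nazarov and Vinberg \cite{KNV11}, which describes $\mathbb C[\fg]$ in this way.
Lemma \ref{coh} uses a device of Demazure and Broer \cite{Bro93}. The embedding of
Proposition \ref{embed} is obtained from the regular centralizer by Ng\^o's
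argument \cite[2.1.1]{Ng10}. The proof of versality is in the spirit of
Wirthm\"uller \cite{Wi80}. We rely on two classification results: the finiteness
of the number of nilpotent orbits in $\fg$, and Artin's list \cite{Ar77}, from
which we use that an RDP is determined by its type and its Tjurina number.

\section{Forms of the nilradical}

A \emph{base} is the spectrum of a complete noetherian local $\Lambda$-algebra
with residue field $k$. The subscript $s$ denotes a closed fibre. An excellent
flat $\Lambda$-scheme is called \emph{smooth} if it and its fibre over $k$ are
regular. So a smooth base is the spectrum of a power series ring over $\Lambda$.

Let $\Phi^+$ be the set of roots of $\fn$, let $N=\#\Phi^+$ and let $r$ be the
rank. The letters $\alpha,\beta$ always denote simple roots, and $\theta$ is the
highest root. Roots have square $2$. Every positive root is reached from a simple
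root, and leads to $\theta$, by a chain of roots with steps
$\gamma\mapsto\gamma+\beta$. At each step $(\gamma,\beta)=-1$ and
$(\gamma+\beta,\beta)=1$.

Fix a Chevalley basis $e_\gamma$ and the corresponding isomorphisms
$u_\gamma:\mathbb G_a\to U_\gamma$. Let $P_\beta$ be the minimal parabolic
subgroup attached to $\beta$ and $\fn_\beta$ its nilradical. The fibres of
$G/B\to G/P_\beta$ are called \emph{$\beta$-lines}. A character $\lambda$ of $B$
is regarded as a $B$-module, and $L_\lambda$ denotes the associated line bundle on
the base of any $B$-torsor. On a $\beta$-line $L_\lambda$ has degree
$-(\lambda,\beta)$.

The cohomology of a $B$-module $M$ is computed by the normalized complex
\[
C^j(M)=\bigl(M\otimes\sO(U)_+^{\otimes j}\bigr)^T .
\]
Only those weights of $M$ that are sums of at least $j$ simple roots contribute to
$C^j(M)$. The $\alpha$-coordinate on $U$ is a cocycle
$\eta_\alpha\in C^1(\alpha)$. On an $\alpha$-line it gives a nonzero class in
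$H^1(\PP^1,\sO(-2))$.

\begin{definition}
A \emph{form} is an action of $B$ on $\fu=\Sp k[y_\gamma:\gamma\in\Phi^+]$ such
that $y_\gamma(ty)=\gamma(t)y_\gamma(y)$ for $t\in T$, the origin is fixed, and
the tangent space at the origin is the $B$-module $\fn$, with
$\partial/\partial y_\gamma=e_\gamma$. A \emph{deformation} of $\fu$ over a base
$R=\Sp A$ is an action of $B$ on the $R$-scheme $\fB=\Sp A[y_\gamma]$, with the
same action of $T$, whose closed fibre is $\fu$. Isomorphisms are arbitrary
$B$-equivariant isomorphisms over the base.
\end{definition}

For reasons of weight, $U$ changes $y_\gamma$ by a polynomial in the coordinates
of smaller height. So the coordinates of height less than $h$ define a quotient
$\fB_{<h}$ of $\fB$. To extend the action from $\fB_{<h}$ to $\fB_{<h+1}$ is to
give, for each $\gamma$ of height $h$, a $1$-cocycle $c_\gamma$ with values in
$\sO(\fB_{<h})\otimes\gamma$. In height one $c_\alpha=x_\alpha\eta_\alpha$ for
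some $x_\alpha\in\fm_A$. In particular each $y_\alpha$ is a semi-invariant on
$\fu$. For $\lambda=\sum n_\alpha\alpha$ we write
$y^\lambda=\prod y_\alpha^{n_\alpha}$.

\begin{lemma}\label{coh}
\textup{(1)} $H^j(B,k[\fn]\otimes\gamma)=0$ for $\gamma\in\Phi^+$ and $j\ge2$.

\textup{(2)} In any form $\fu$ the set where $\prod y_\alpha\ne0$ is a single
$B$-orbit.
\end{lemma}

\begin{proof}
Consider the exact sequence
\[
0\to k[\fn]\otimes(\lambda-\beta)\xrightarrow{\,y_\beta\,}k[\fn]\otimes\lambda
\to k[\fn_\beta]\otimes\lambda\to0 .
\]
Since $k[\fn_\beta]$ is a $P_\beta$-module, the last term has no invariants if
$(\lambda,\beta)>0$, and no cohomology at all if $(\lambda,\beta)=1$. This reduces
(1) to the case of a simple root, where $C^j=0$ for $j\ge2$.

It also shows that every nonconstant semi-invariant on $\fn$ is divisible by some
$y_\beta$, because a nonzero sum $\lambda$ of simple roots has $(\lambda,\beta)>0$
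for some $\beta$. So the semi-invariants on $\fn$ are the multiples of the
$y^\lambda$. By taking terms of lowest degree, the same is true on $\fu$. Hence
$\fu$ has no nonconstant rational invariant, and by Rosenlicht's theorem it has an
open orbit. This orbit is affine, since $B$ is soluble. So its complement is a
divisor, which is defined by a semi-invariant.
\end{proof}

\begin{lemma}\label{lift}
Suppose that the action on $\fB_{<h}$ has been constructed, where $h\ge2$, and
that $\gamma$ has height $h$. Let $I\subset k[\fu_{<h}]$ be the ideal of the
origin. Then every $1$-cocycle with values in $(I/I^2)\otimes\gamma$ lifts to one
with values in $I\otimes\gamma$. Every $1$-cocycle with values in
$k[\fu_{<h}]\otimes\gamma$ lifts to one with values in
$\sO(\fB_{<h})\otimes\gamma$.
\end{lemma}

\begin{proof}
The module $(I^n/I^{n+1})\otimes\gamma$ embeds in $S^n\fn^*\otimes\gamma$, and
the cokernel has no weight of positive height. So its $H^j$ vanishes for $j\ge2$,
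by Lemma \ref{coh}. Since $C^\bullet(I^n\otimes\gamma)=0$ for large $n$, we get
$H^j(B,I^n\otimes\gamma)=0$ for all $j\ge2$ and $n\ge0$. The case $n=2$ gives the
first statement. The case $n=0$ gives the second, because
$C^\bullet(\sO(\fB_{<h})\otimes\gamma)$ is a bounded complex of finite free
$A$-modules.
\end{proof}

Let $\xi_\gamma$ be the vector field on $\fB$ by which $e_\gamma$ acts. Then
$x_\gamma=\xi_\gamma(y_\gamma)$ has weight zero, so it is an element of $\fm_A$.
For simple roots this agrees with the notation above. We say that $\fB$ is
\emph{transverse} if $R$ is smooth and the $x_\alpha$ are part of a system of
coordinates on $R$ over $\Lambda$.

\begin{corollary}\label{transverse}
Every form has a transverse deformation.
\end{corollary}

\begin{proof}
Take $A=\Lambda[[x_\alpha]]$ and $c_\alpha=x_\alpha\eta_\alpha$, and lift the other
cocycles by Lemma \ref{lift}.
\end{proof}

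Suppose that $[e_\gamma,e_\delta]=\kappa e_{\gamma+\delta}$, where $\kappa=\pm1$.
Then $[\xi_\gamma,\xi_\delta]=-\kappa\xi_{\gamma+\delta}$. Apply this to
$y_{\gamma+\delta}$ and evaluate on the zero section. Modulo $\fm_A$ the linear
terms of the vector fields are those of $\fn$, so
\[
x_{\gamma+\delta}\equiv x_\gamma+x_\delta\pmod{\fm_A^2}.
\]
Any two distinct positive roots are part of a basis of the root lattice. So, if
$\fB$ is transverse, the \emph{root divisors} $\{x_\gamma=0\}$ are distinct,
irreducible and smooth over $\Lambda$. Let $R^\circ$ be the complement of all of
them and $R_\gamma$ the complement of all but $\{x_\gamma=0\}$. Let
$\ell_\gamma\subset\fB$ be the $y_\gamma$-axis. It is the fixed scheme of
$\ker\gamma\subset T$, so it is stable under $TU_\gamma$, and $u_\gamma(c)$ acts on
it by translation through $cx_\gamma$.

\begin{proposition}\label{formula}
Suppose that $\fB$ is transverse.

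\textup{(1)} Over $R^\circ$ the orbit map of the zero section identifies $\fB$ with
$B/T\times R^\circ$. Over $R_\gamma$ the morphism
$B\times^{TU_\gamma}\ell_\gamma\to\fB$ is an isomorphism.

\textup{(2)} For $H=B$ or $G$,
\[
\Gamma(H\times^B\fB,\sO)=\bigl\{\phi\in A[H/T]\bigm|
e_\gamma^{(n)}\phi\in x_\gamma^nA[H]\ \text{for all}\ \gamma\in\Phi^+,\ n\ge0\bigr\}.
\]
In particular $\fB$ is determined by its root divisors.
\end{proposition}

\begin{proof}
The morphisms in (1) are $T$-equivariant morphisms between affine spaces with
positive weights, and their differentials along the zero section are invertible.
So they are isomorphisms.

A function on $H\times^B\fB$ is therefore determined by its restriction
$\phi\in A[H/T]$ to the zero section. Its pullback to $H\times\ell_\gamma$ is
\[
\phi\bigl(g\,u_\gamma(y_\gamma/x_\gamma)\bigr)
=\sum_n y_\gamma^n\,x_\gamma^{-n}\,(e_\gamma^{(n)}\phi)(g).
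\]
So the conditions in (2) are necessary. Conversely, by (1) they imply regularity
over each $R_\gamma$. This is enough, since $H\times^B\fB$ is normal and the
complement of $\bigcup R_\gamma$ has codimension at least $2$.
\end{proof}

\section{The form attached to a rational double point}

From now on an RDP $X_s$ is the spectrum of a complete local ring, and the
exceptional curves $E_\alpha$ in its minimal resolution $X'_s$ are indexed by the
simple roots. A \emph{resolved deformation} over a base $R=\Sp A$ is a deformation
$X_R$ of $X_s$ together with a projective morphism $X'\to X_R$, where $X'$ is flat
over $R$ with closed fibre $X'_s$. Then $H^0(X',\sO)=\sO(X_R)$, the group $H^2$
vanishes for all coherent sheaves on $X'$, and $H^1$ commutes with base change. We
recall the result on which this paper is built.

\begin{theorem}[{\cite{Ar74}, \cite[\S2]{SB21}}]\label{SB}
Let $X\to S$ be the miniversal deformation of $X_s$ over $\Lambda$.

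\textup{(1)} There are a finite morphism $R\to S$ of smooth bases and a resolved
deformation $X'\to X\times_SR$ with the following property. For every base $R_1$
over $S$, every resolved deformation with underlying family $X\times_SR_1$ is
pulled back from $X'$ by an $S$-morphism $R_1\to R$.

\textup{(2)} $W$ acts effectively on $R$ and $R/W=S$.

\textup{(3)} For $\gamma\in\Phi^+$ the fixed locus of the reflexion $s_\gamma$ is
a divisor $D_\gamma$, smooth over $\Lambda$. It is the locus where $\gamma$ is the
class of an effective exceptional cycle. The divisor $D_\alpha$ is the subscheme
over which $E_\alpha$ lifts, and the $D_\alpha$ are transverse over $\Lambda$.
\end{theorem}

The cover is \'etale outside the discriminant $\Delta\subset S$, whose inverse
image is $\bigcup D_\gamma$. Since $W$ is transitive on the roots, $\Delta$ is
irreducible. Its generic point has characteristic zero, and the fibre there has
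just one singular point, a node. So the inertia group at the generic point of
$D_\gamma$ is $\{1,s_\gamma\}$.

\begin{definition}
Let $X'$ be a resolved deformation and $\fB$ a deformation of a form over the same
base. A \emph{classifying map} is a morphism $f:X'\to[\fB/B]$ over the base (that
is, a $B$-torsor on $X'$ with an equivariant morphism to $\fB$) such that, on the
closed fibre and for every $\alpha$, the section $f^*y_\alpha$ of $L_\alpha$ has
divisor $E_\alpha$ and the class $f^*\eta_\alpha\in H^1(X'_s,L_\alpha)$ is nonzero.
\end{definition}

On $X'_s$ put $L_\alpha=\sO(E_\alpha)$, define $L_\gamma$ by linearity, and let
$\sigma_\alpha$ be a section of $L_\alpha$ with divisor $E_\alpha$.

\begin{lemma}\label{surface}
Each $H^1(X'_s,L_\gamma)$, $\gamma\in\Phi^+$, is one-dimensional. If
$\gamma+\beta$ is also a root then multiplication by $\sigma_\beta$ is an
isomorphism $H^1(X'_s,L_\gamma)\to H^1(X'_s,L_{\gamma+\beta})$.
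\end{lemma}

\begin{proof}
The cokernel of $L_\gamma\to L_{\gamma+\beta}$ is $\sO_{E_\beta}(-1)$. Since the
singularity is rational, $H^1(X'_s,L_\alpha)=H^1(E_\alpha,\sO(-2))$.
\end{proof}

By Nakayama's lemma for complete modules, any class in $H^1(X',L_\gamma)$ that is
nonzero on the closed fibre generates this module over $A$.

\begin{theorem}\label{exist}
Every resolved deformation $X'$ has a classifying map to some deformation $\fB$ of
some form.
\end{theorem}

\begin{proof}
Lift the $L_\alpha$ to $X'$ and choose generators
$\epsilon_\alpha\in H^1(X',L_\alpha)$. These define a torsor under $B/[U,U]$. It
lifts to a $B$-torsor, because the obstructions lie in the groups
$H^2(X',L_\gamma)=0$. We fix such a torsor; on it $\eta_\alpha$ induces
$\epsilon_\alpha$. The Dynkin diagram is a tree, so by Lemma \ref{surface} we can
scale the $\sigma_\alpha$ to make
\begin{equation}\label{scale}
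\sigma_\beta\epsilon_\alpha=\sigma_\alpha\epsilon_\beta\quad\text{in}\quad
H^1(X'_s,L_{\alpha+\beta})
\end{equation}
for all adjacent $\alpha,\beta$. We construct $\fB$ and $f$ together, by induction
on the height.

\emph{Height one.} Let $0\to L_\alpha\to\sV\to\sO\to0$ be the extension with class
$\epsilon_\alpha$. We need a section of $\sV$ which restricts to $\sigma_\alpha$ on
$X'_s$ and whose image in $\sO(X_R)$ is a constant $x_\alpha\in\fm_A$. Indeed, such
a section is the same thing as a lift of the torsor to the line on which $B$ acts
with cocycle $x_\alpha\eta_\alpha$.

Since $\epsilon_\alpha$ is a generator, $H^1(X',\sV)=0$. So $\sigma_\alpha$ lifts
to a section $v$ of $\sV$, and the image of $v$ lies in $\fm_A\sO(X_R)$. The
cokernel of $H^0(\sV)\to\sO(X_R)$ is $H^1(L_\alpha)$, which is generated over $A$
by the class of $1$. Thus $\sO(X_R)$ is the sum of $A$ and the image of
$H^0(\sV)$. After changing $v$ by an element of $\fm_AH^0(\sV)$ its image
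therefore lies in $\fm_A$.

\emph{Height $h\ge2$.} Suppose that $f:X'\to[\fB_{<h}/B]$ has been constructed and
that $\gamma$ has height $h$. We need a cocycle $c$ with values in
$\sO(\fB_{<h})\otimes\gamma$ such that
\begin{enumerate}
\item[(a)] its restriction $\bar c$ to the closed fibre has values in
$I\otimes\gamma$, and modulo $I^2$ is the cocycle given by the adjoint action on
$\fn$;
\item[(b)] $f^*c=0$ in $H^1(X',L_\gamma)$.
\end{enumerate}
Then $c$ defines the action on $y_\gamma$. By (a) the closed fibre remains a form,
and by (b) $f$ lifts to the new coordinate.

Choose a chain of roots from a simple root $\alpha$ to $\gamma$ and consider the
cocycle
\[
z=y^{\gamma-\alpha}\eta_\alpha\in C^1(I^{h-1}\otimes\gamma).
\]
By Lemma \ref{surface}, $f^*z$ spans $H^1(X'_s,L_\gamma)$. If $h=2$ and
$\gamma=\alpha+\beta$, let $\bar c$ be the linear cocycle
$\pm(y_\beta\eta_\alpha-y_\alpha\eta_\beta)$; then $f^*\bar c=0$ by
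\eqref{scale}. If $h\ge3$, choose any $\bar c$ that satisfies (a), by Lemma
\ref{lift}. Adding a multiple of $z$ does not disturb (a), so again we can arrange
that $f^*\bar c=0$.

Now lift $\bar c$ and $z$ to cocycles $c$ and $\tilde z$ over $A$, by Lemma
\ref{lift}. Then $f^*\tilde z$ generates $H^1(X',L_\gamma)$, and
$f^*c=a\,f^*\tilde z$ with $a\in\fm_A$. Replace $c$ by $c-a\tilde z$.
\end{proof}

\begin{proposition}\label{divisors}
Let $R$ be the Weyl group cover of $X_s$. Let $X'_1$ be the resolved deformation
pulled back by a morphism $\psi:R_1\to R$ of bases, and $f:X'_1\to[\fB/B]$ a
classifying map.

\textup{(1)} $x_\alpha$ generates the ideal of $\psi^{-1}(D_\alpha)$.

\textup{(2)} If $\fB$ is transverse then $\psi^{-1}(D_\gamma)=\{x_\gamma=0\}$ as
sets, for every $\gamma\in\Phi^+$.
\end{proposition}

\begin{proof}
(1) Modulo $x_\alpha$ the function $f^*y_\alpha$ is a section of $L_\alpha$, so
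$E_\alpha$ lifts. Conversely, suppose that $E_\alpha$ lifts to $\sE$ over a closed
subscheme of $R_1$. Over this subscheme $H^1(\sE,L_\alpha)$ is free of rank one,
with basis $f^*\eta_\alpha$. But $x_\alpha\eta_\alpha$ is the coboundary of
$y_\alpha$, so $x_\alpha$ vanishes there.

(2) By (1) we can assume that $\gamma$ is not simple. The homomorphism
\[
f^*:H^1(B,\sO(\fB)\otimes\gamma)\to H^1(X'_1,L_\gamma)
\]
is surjective, since its image contains $f^*\tilde z$, with $\tilde z$ as in the
last proof. Let $\delta\ne\gamma$. By Proposition \ref{formula}, over the
complement of the root divisors other than $\{x_\delta=0\}$ the source is
$H^1(TU_\delta,\sO(\ell_\delta)\otimes\gamma)$. This vanishes, because $\gamma$ is
not a multiple of $\delta$. So, outside a subset of codimension $2$, the support
of $H^1(X'_1,L_\gamma)$ lies in $\{x_\gamma=0\}$.

On the other hand, over a point of $\psi^{-1}(D_\gamma)$ there is an exceptional
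cycle $Z$ of class $\gamma$, and $\chi(L_\gamma|_Z)=-1$. So the support contains
$\psi^{-1}(D_\gamma)$. This set is non-empty and is defined by one equation, so it
is the irreducible divisor $\{x_\gamma=0\}$.
\end{proof}

\begin{corollary}\label{unique}
Over the Weyl group cover $R$ there is a transverse deformation $\fB_X$ whose root
divisors are the $D_\gamma$. It is unique up to isomorphism; let $\fu_X$ be its
closed fibre. If any resolved deformation of $X_s$ has a classifying map to a
transverse deformation of a form $\fu$, then $\fu\cong\fu_X$.
\end{corollary}

\begin{proof}
Theorem \ref{exist} gives $\fB_X$, together with a classifying map. By Theorem
\ref{SB} and Proposition \ref{divisors} it is transverse and has the right root
divisors. It is unique by Proposition \ref{formula}.

Now suppose that the resolved deformation pulled back by $\psi$ has a classifying
map to a transverse $\fB$. It also has one to $\psi^*\fB_X$. By Proposition
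\ref{divisors}, $\psi^*\fB_X$ is transverse and has the same root divisors as
$\fB$. So the two are isomorphic.
\end{proof}

\section{The Springer resolution of a form}

In this section $\fB\to R=\Sp A$ is any transverse deformation of any form $\fu$.
Put $V=\operatorname{End}(\fg)$.

\begin{proposition}\label{embed}
There is a $B$-equivariant closed embedding $\fB\to V\times R$ which, on the closed
fibre, takes the origin to $0$ and has differential $\ad:\fn\to V$ there.
\end{proposition}

\begin{proof}
Choose a section $\kappa$ of $\fB\to R$ through the open orbit of $\fu$, and let
$J\subset B\times R$ be its stabilizer. By semicontinuity every fibre of $J$ has
dimension at most $r$. So the orbit of $\kappa$ is open in every fibre, and the
orbit map $B\times R\to\fB$ is flat. Hence $J$ is flat over $R$, and the orbit map
is a $J$-torsor over an open subscheme $\fB^\circ$. The complement of $\fB^\circ$
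contains no fibre and is empty over $R^\circ$, so it has codimension at least $2$.

The generic fibre of $J$ is a torus, so $J$ is commutative. Therefore
$(b,j)\mapsto bjb^{-1}$ descends to a morphism $\fB^\circ\times_RJ\to B$. By
flatness $\Gamma(\fB^\circ\times_RJ,\sO)=\sO(\fB)\otimes_A\sO(J)$, so this extends
to a morphism
\[
\iota:\fB\times_RJ\to B .
\]
It satisfies $\iota(by,j)=b\,\iota(y,j)\,b^{-1}$ and $\iota(\kappa,j)=j$.

Restrict to the closed fibre. The centre of $B$ is trivial, so $\iota(0,j)=1$. The
differential of $\iota$ in $y$ at the origin is a homomorphism
$\fn\to\fb\otimes\sO(J_s)$ of $B$-modules. The structure constants are $\pm1$, so
every $B$-homomorphism $\fn\to\fb$ is a multiple of the inclusion. The differential
is therefore the inclusion multiplied by some $g\in\sO(J_s)$.

We claim that $g\ne0$. For reasons of weight, the $T$-component of $\iota(y,j)$ is
$1$ and its $\alpha$-coordinate is $y_\alpha g(j)$. So if $g=0$ then
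$J_s\subset[U,U]$. Consider the family of actions
$y\mapsto\varepsilon^{-1}b(\varepsilon y)$, for $\varepsilon\in\A^1$, which
degenerates $\fu$ to $\fn$. The point $e=\sum e_\alpha$ lies in the open orbit for
every $\varepsilon$, by Lemma \ref{coh}, so its stabilizers form a flat family. For
$\varepsilon\ne0$ they are conjugate to $J_s$. Hence the stabilizer of $e\in\fn$
lies in $[U,U]$. This is absurd, since its Lie algebra contains $e$.

Choose a linear form on $\sO(J_s)$ with value $1$ at $g$. Each
$\sO(J)/\fm_A^n\sO(J)$ is free over $A/\fm_A^n$, so this lifts to an $A$-linear map
$\rho:\sO(J)\to A$. Define $\fB\to V\times R$ by
\[
y\mapsto\rho\bigl(\operatorname{Ad}\iota(y,\cdot)-1\bigr).
\]
This is equivariant and has the stated differential, which is injective because
$G$ is adjoint. So for each $\gamma$ some linear form on $V$ pulls back to a unit
times $y_\gamma$ plus a polynomial in coordinates of smaller height. Hence the
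morphism is a closed embedding.
\end{proof}

Next we record what we need about the linear form. For an algebra $M$ with an
action of $T$, let $\overline M$ be its quotient by the ideal generated by the
nonzero weight spaces. Then $\Sp\overline M=(\Sp M)^T$.

\begin{lemma}\label{linear}
Over $k$, we have $H^j(G\times^B\fn,\sO)=0$ for $j>0$. The graded ring
$M_0=\Gamma(G\times^B\fn,\sO)$ is generated as a $k[\fg]$-module by homogeneous
elements of weight zero, and $\dim\overline{M_0}=\#W$.
\end{lemma}

\begin{proof}
In $G/B\times\fg$ the subscheme $G\times^B\fb$ is cut out by a regular section of
the tangent bundle of $G/B$. The groups $H^j(G/B,\Omega^i)$ vanish for $i\ne j$,
are trivial $G$-modules, and have total dimension $\#W$ \cite[II.6.18]{Ja03}. So
the Koszul complex shows that $G\times^B\fb$ has no higher cohomology. It also
shows that its ring of functions $M_1$ is a free $k[\fg]$-module of rank $\#W$,
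with a homogeneous basis of weight zero.

In $G\times^B\fb$ the subscheme $G\times^B\fn$ is cut out by the $r$ linear
coordinates on $\fb/\fn$. Its cohomology is computed by their Koszul complex on
$M_1$, which lies in degrees $\le0$. So it is concentrated in degree $0$, and $M_0$
is the quotient of $M_1$ by these $r$ elements.

Finally $\overline{M_1}=M_1\otimes_{k[\fg]}k[\ft]$ is free of rank $\#W$ over
$k[\ft]$. The only nilpotent element of $\ft$ is $0$, so the same $r$ elements of
degree one are a system of parameters in this Cohen--Macaulay ring. The quotient
$\overline{M_0}$ therefore has dimension $\#W$.
\end{proof}

Put
\[
\tG=G\times^B\fB,\quad Y=\Sp\Gamma(\tG,\sO),\qquad
\tN=G\times^B\fu,\quad \sN=\sN(\fu)=\Sp\Gamma(\tN,\sO),
\]
and write $\pi$ for both $\tG\to Y$ and $\tN\to\sN$. By Proposition \ref{embed},
$\tG$ is closed in $G/B\times V\times R$. So $\pi$ is projective and $Y$ is finite
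over $V\times R$. The scheme-theoretic fibre of $\tN$ over $0\in V$ is the zero
section $G/B$; let $o$ denote its image in $\sN$ or in $Y$. Every non-empty closed
$T$-stable subset of $\fB$ contains the origin of $\fu$. Hence
\begin{equation}\label{origin}
\text{every non-empty closed $G$-stable subset of $Y$ or of $\sN$ contains $o$.}
\end{equation}

\begin{proposition}\label{vanish}
\textup{(1)} $H^j(\tN,\sO)$ and $H^j(\tG,\sO)$ vanish for $j>0$. The scheme $Y$ is
flat over $R$ with closed fibre $\sN$.

\textup{(2)} $\widehat\sO_{\sN,o}$ has a complete $G$-stable filtration whose
associated graded ring is $M_0$.

\textup{(3)} $\sN$ is normal and has finitely many orbits.
\end{proposition}

\begin{proof}
The powers of the ideal of the zero section in $\tN$ have as successive quotients
the vector bundles on $G/B$ associated to the $S^n\fn^*$. These have no higher
cohomology, by Lemma \ref{linear}. The theorem on formal functions now gives (2).
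It also shows that for $j>0$ the support of $R^j\pi_*\sO_{\tN}$ does not contain
$o$. By \eqref{origin} this support is empty.

If $j>0$ were maximal with $H^j(\tG,\sO)\ne0$, then
$H^j(\tG,\sO)\otimes_Ak=H^j(\tN,\sO)=0$, which again contradicts \eqref{origin}. So
a finite \v Cech complex of $\tG$ is a resolution of $\sO(Y)$ by flat $A$-modules.
Hence $\sO(Y)$ is flat and its formation commutes with base change. This proves
(1).

$\sN$ is normal because $\tN$ is. The closure of
$\{(\varepsilon^{-1}y,\varepsilon):y\in\fu,\ \varepsilon\ne0\}$ in $V\times\A^1$ is
$B$-stable and has fibre $\ad\fn$ over $0$. Its $G$-saturation is closed. So the
tangent cone to $G\fu\subset V$ at $0$ lies in $G\ad\fn$, which has finitely many
orbits (see \cite[2.8]{Ja04}; the last cases are due to \cite{HS85}).

Let $Z\subset G\fu$ be closed, irreducible and $G$-stable, with orbits of dimension
at most $d$. Then $Z$ contains $0$. Its tangent cone has dimension $\dim Z$ and
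consists of finitely many orbits, each of dimension at most $d$. So $\dim Z\le d$.
Thus every such $Z$ has a dense orbit, and $G\fu$ has finitely many orbits. So has
$\sN$, which is finite over it.
\end{proof}

The semi-invariant $y_\beta$ is a section of $L_\beta$ on $\tN$. Its zero locus is
the smooth divisor $\sE_\beta=G\times^B\fu_\beta$, where
$\fu_\beta=\{y_\beta=0\}\subset\fu$.

\begin{proposition}\label{subregular}
The morphism $\pi:\tN\to\sN$ is birational, and its exceptional locus is
$\bigcup\sE_\beta$. The image of each $\sE_\beta$ is the closure of the same orbit
$O$, of codimension $2$. Over $O$ each $\sE_\beta$ is a $\PP^1$-bundle whose fibres
project isomorphically to $\beta$-lines in $G/B$.
\end{proposition}

\begin{proof}
We first show that $\fu_\beta\subset V$ is stable under $P_\beta$. It is the closed
fibre of the integral subscheme $\{x_\beta=y_\beta=0\}$ of $\fB$. By Proposition
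\ref{formula} the fibre of this subscheme over the generic point of
$\{x_\beta=0\}$ is the $B$-orbit of the origin. That point is fixed by $TU_\beta$.
As a vector in $V$ it is therefore fixed by the Levi subgroup of $P_\beta$, and its
$B$-orbit is a $P_\beta$-orbit. The claim follows on taking closures.

So $\sE_\beta$ is a $\PP^1$-bundle over the smooth variety
$Z_\beta=G\times^{P_\beta}\fu_\beta$, of dimension $2N-2$, and $\pi|_{\sE_\beta}$
factors through $Z_\beta$.

Conversely, a complete curve in a fibre of $\pi$ embeds in $G/B$. The sum of the
positive roots gives the inverse of an ample line bundle on $G/B$, so some
$L_\beta$ has negative degree on the curve, which then lies in $\sE_\beta$. The
fibres of $\pi$ are connected, so by Zariski's Main Theorem $\pi$ is an open
immersion outside $\bigcup\sE_\beta$.

Next we use Steinberg's count of dimensions. Project $Z_\beta\times_VZ_\beta$ to
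$(G/P_\beta)^2$. The fibre over $(P_\beta,wP_\beta)$ is
$\fu_\beta\cap w\fu_\beta$. Each of its components contains $0$, so its dimension
is at most $\dim(\fn_\beta\cap w\fn_\beta)$. This number is the codimension of the
$G$-orbit of $(P_\beta,wP_\beta)$. Hence $\dim Z_\beta\times_VZ_\beta\le2N-2$, and
$Z_\beta\to\sN$ is generically finite onto its image.

For $\gamma=\sum n_\beta\beta\in\Phi^+$ put $\sE_\gamma=\sum n_\beta\sE_\beta$. If
$\gamma+\beta$ is a root then the kernel of
$\sO_{\sE_{\gamma+\beta}}\to\sO_{\sE_\gamma}$ is $L_{-\gamma}|_{\sE_\beta}$. This
has degree $-1$ on the fibres of $\sE_\beta\to Z_\beta$, so $R\pi_*$ kills it. By
induction, restriction gives isomorphisms
\begin{equation}\label{push}
\pi_*\sO_{\sE_\theta}\cong\pi_*\sO_{\sE_\beta}=\pi_*\sO_{Z_\beta}
\end{equation}
for all $\beta$. So the $Z_\beta$ all have the same image. It has codimension $2$,
and by Proposition \ref{vanish} it contains a dense orbit $O$.

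Over $O$ each $Z_\beta$ is finite. So in a neighbourhood of $O$ the fibres of
$\pi$ have dimension at most one, and $R^1\pi_*$ is right exact. The line bundle
$\sO(-\sE_\theta)=L_{-\theta}$ is generated by its sections, since $\theta$ is
dominant. Hence $R^1\pi_*\sO(-\sE_\theta)=0$ near $O$. With \eqref{push} this shows
that $\sO_{\sN}\to\pi_*\sO_{Z_\beta}$ is surjective near $O$. So $Z_\beta$ maps
isomorphically to $O$ over $O$.
\end{proof}

We call $O$ the \emph{subregular} orbit. Let $\nu\in O(k)$ and $m=\dim O$. Suppose
that $\sN$ is the closed fibre of a flat scheme $Y_1$ over a base. A \emph{slice}
in $Y_1$ at $\nu$ is a scheme
\[
\Sigma=\Sp\widehat\sO_{Y_1,\nu}/(v_1,\dots,v_m),
\]
where $v_1,\dots,v_m$ restrict to local coordinates on $O$ at $\nu$. We make no
assumption that the orbit map $G\to O$ is separable.

\begin{proposition}\label{slice}
Let $\Sigma$ be a slice in $Y$ and put $\Sigma'=\Sigma\times_Y\tG$. Then $\Sigma_s$
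is an RDP of the type of $G$, the morphism $\Sigma'\to\Sigma$ is a resolved
deformation of it over $R$, and $\Sigma'\to\tG\to[\fB/B]$ is a classifying map.
Consequently $\fu\cong\fu_{\Sigma_s}$, and the singular locus of $\sN$ is
$\overline O$.
\end{proposition}

\begin{proof}
By Proposition \ref{subregular} the fibre over $\nu$ is a union of lines
$C_\beta\subset\sE_\beta$, one for each $\beta$. The morphism $\sE_\beta\to O$ is
smooth along $C_\beta$. So at each point of $C_\beta$ the functions
$v_1,\dots,v_m,y_\beta$ are part of a regular system of parameters on $\tN$. Hence
$\Sigma'$ is flat over $R$, its closed fibre $\Sigma'_s$ is a regular surface, and
$y_\beta$ cuts out $C_\beta$ on $\Sigma'_s$. It follows that
$C_\alpha\cdot C_\beta=-(\alpha,\beta)$.

By Proposition \ref{vanish}, the cohomology of $\sO_{\Sigma'_s}$ is computed by the
Koszul complex of the $v_i$ on $\widehat\sO_{\sN,\nu}$. So it is concentrated in
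degree zero, where it is $\sO(\Sigma_s)$, and the $v_i$ are a regular sequence on
$\sN$. Thus $\Sigma$ is flat over $R$, and $\Sigma_s$ is a rational singularity
with minimal resolution $\Sigma'_s$. The class $\eta_\beta$ is nonzero on
$C_\beta$, so we have a classifying map and Corollary \ref{unique} applies.

Finally, $\sN$ is smooth outside $\overline O$. If it were smooth at $\nu$ then
$\Sigma_s$ would be regular.
\end{proof}

\section{The adjoint quotient}

Now fix an RDP $X_s$. Let $R=\Sp A\to S$ be its Weyl group cover and take
$\fB=\fB_X$. Put $M=\sO(Y)$. By Proposition \ref{formula}, $M$ is a subring of
$A[G/T]$. The group $W$ acts on $A[G/T]$ by
$(w\phi)(gT,t)=\phi(gwT,w^{-1}t)$, and this action commutes with that of $G$.

\begin{proposition}\label{descent}
$M$ is stable under $W$, and $M^W\otimes_{\sO(S)}A\to M$ is an isomorphism.
\end{proposition}

\begin{proof}
Since $M$ is flat over $A$, it is the intersection of its localizations at the
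primes $\mathfrak p$ of height one in $A$. If $\mathfrak p$ is not the generic
point of a root divisor then $M_{\mathfrak p}=A_{\mathfrak p}[G/T]$.

Let $A_\gamma$ be the local ring at the generic point of $D_\gamma$; it contains
$\Q$. Decompose $\Q[G]$ under right translation by the $SL_2$ attached to $\gamma$.
Let $K_{\gamma,n}$ be the space of $T$-invariants in the isotypic part whose simple
submodules have dimension $2n+1$. On $K_{\gamma,n}$ the operator $e_\gamma^i$ is
injective for $i\le n$ and zero for $i>n$. So Proposition \ref{formula} gives
\begin{equation}\label{local}
M\otimes_AA_\gamma=\bigoplus_{n\ge0}x_\gamma^nA_\gamma\otimes_\Q K_{\gamma,n}.
\end{equation}
The spaces $K_{\gamma,n}$ and the divisor $D_\gamma$ depend only on the reflexion
$s_\gamma$. Hence $W$ permutes the localizations of $M$, and so preserves $M$.

The reflexion $s_\gamma$ acts on $K_{\gamma,n}$ by $(-1)^n$. It acts trivially on
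$A_\gamma/(x_\gamma)$ and by $-1$ on $(x_\gamma)/(x_\gamma^2)$. So it acts
trivially on the reduction of \eqref{local} modulo $x_\gamma$.

The ring $A$ is free over $\sO(S)$. So both $M^W\otimes A$ and $M$ are the
intersections of their localizations at the primes of height one in $\sO(S)$, and
it is enough to compare them there. Outside $\Delta$ this is Galois descent. At the
generic point of $\Delta$ we can replace $W$, after an \'etale base change, by the
inertia group $\{1,s_\gamma\}$, and choose $x_\gamma$ to be anti-invariant. Then
$M=M^+\oplus M^-$, and we have just seen that $M^-\subset x_\gamma M$. So
$M^-=x_\gamma M^+$, as required.
\end{proof}

Define $\fG=\Sp M^W$ and let $\chi:\fG\to S$ be the structure morphism. This is the
formula of the introduction, and $Y=\fG\times_SR$.

\begin{theorem}\label{smooth}
Statements \textup{(1)--(3)} of Theorem \ref{intro1} hold.
\end{theorem}

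\begin{proof}
By faithfully flat descent $\chi$ is flat and of finite type, and its closed fibre
is $\sN=\sN(\fu_X)$. Also $\sO(\fG)^G=(M^G)^W=A^W=\sO(S)$.

The locus where $\pi:\tG\to Y$ is an open immersion meets the closed fibre, by
Proposition \ref{subregular} and Zariski's Main Theorem. So it meets every fibre of
the smooth morphism $\tG\to R$. These fibres are irreducible, which proves (2).

Next we identify $\fG^T$. A $T$-fixed point of $Y$ lifts to one of $\tG$, and
$\tG^T=W\times R$. So $\fG^T$ is finite over $S$, and its closed fibre $\sN^T$ is
supported at $o$. By Proposition \ref{vanish}(2), $\sO(\sN^T)$ has a filtration
whose associated graded ring is a quotient of $\overline{M_0}$. So $\sO(\fG^T)$ is
generated over $\sO(S)$ by $\#W$ elements, by Lemma \ref{linear}. The zero section
of $\fB$ gives a morphism $R\to\fG^T$, and we get homomorphisms
\begin{equation}\label{fixed}
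\sO(S)^{\oplus\#W}\twoheadrightarrow\sO(\fG^T)\to A .
\end{equation}

We claim that the composite is surjective in codimension one. After base change to
$R$, we must show that $M\to A\otimes_{\sO(S)}A$ is surjective at each prime
$\mathfrak p$ of height one in the second factor. The target embeds in
$\prod_{w\in W}A_{\mathfrak p}$, and the resulting map is evaluation at the points
$wT\in G/T$. If $\mathfrak p$ is not a root divisor then this map is surjective,
because $W$ is closed in $G/T$.

At $D_\gamma$ the target lies in the module of tuples $(a_w)$ with
$a_w\equiv a_{ws_\gamma}$ modulo $x_\gamma$. The orbits of the right action of
$SL_2$ through the cosets $wT$, for $w\in W/\langle s_\gamma\rangle$, give disjoint
closed copies of $SL_2/\mathbb G_m$ in $G/T$. By complete reducibility, restriction
to their union is surjective on each isotypic part. Hence $K_{\gamma,0}$ gives all
rational tuples with $a_{ws_\gamma}=a_w$, and $K_{\gamma,1}$ gives all those with
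$a_{ws_\gamma}=-a_w$. The claim now follows from \eqref{local}.

Since $A$ is free of rank $\#W$, both maps in \eqref{fixed} are therefore
isomorphisms. So $\fG^T=R$.

Let $\tau=\dim S\otimes k$. The local ring of $\fG\otimes k$ at $o$ has dimension
$\tau+2N$. The part of weight zero in its cotangent space is the cotangent space of
$\fG^T\otimes k=R\otimes k$, which has dimension $\tau$. The part of nonzero weight
is the same as for $\sN$. By Proposition \ref{vanish}(2) and Lemma \ref{linear} it
is spanned by $2N$ elements, one for each root. So $\fG\otimes k$ is regular at
$o$, and therefore so is $\fG$. Their non-regular loci are closed and $G$-stable,
so they are empty by \eqref{origin}. This completes the proof of (1).

It follows that $\sN$ is a local complete intersection. The rest of (3) is
contained in Propositions \ref{vanish}--\ref{slice}.
\end{proof}

\section{Versality, and the classification of forms}

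We keep the notation of the last section.

\begin{theorem}\label{versal}
Let $\Sigma$ be any slice in $\fG$. Then $\Sigma_s\cong X_s$, the morphism
$\Sigma\to S$ is a miniversal deformation, and $\Sigma\times_{\fG}\tG\to R$ is
Artin's simultaneous resolution of it.
\end{theorem}

\begin{proof}
The scheme $\Sigma\times_SR$ is a slice in $Y$. So by Proposition \ref{slice},
$\Sigma\to S$ is a deformation of an RDP of the same type as $X_s$. By Proposition
\ref{divisors} its fibres are singular exactly over $\Delta$, and the geometric
fibre over the generic point of $\Delta$ has just one singular point, a node. By
Theorem \ref{smooth}, $\Sigma$ is smooth over $\Lambda$. The miniversal family
$X\to S$ has all these properties too. We compare the two families.

Write either of them as $\Sp\sO(S)[[z_1,z_2,z_3]]/(F)$, and put
\[
C=\sO(S)[[z_1,z_2,z_3]]/(F,\partial F/\partial z_1,\partial F/\partial z_2,
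\partial F/\partial z_3).
\]
This is a finite $\sO(S)$-algebra with support $\Delta$. So it is a complete
intersection of dimension $\dim\Delta$, and all its associated points lie over the
generic point of $\Delta$. Let $\Theta$ be the module of continuous
$\Lambda$-derivations of $\sO(S)$. The Kodaira--Spencer map is
\[
KS:\Theta\to C,\qquad\xi\mapsto\xi(F).
\]

The generic point of $\Delta$ has characteristic zero. Over it we can write
$F=q(z)+\delta$, by the Morse lemma, with $q$ a nondegenerate quadratic form. Since
the total space is regular, $\delta$ is a local equation for $\Delta$. Therefore
$C$ is a subring of the function field $K$ of $\Delta$, and the kernel of $KS$
consists of the derivations that are tangent to $\Delta$. In particular the kernel
is the same for both families. So
\[
KS_\Sigma=c\cdot KS_X\quad\text{for some}\ c\in K .
\]

By versality $KS_X$ is surjective. Also $C_X$ is regular. For if $t_i$ are
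coordinates on $S$, then versality implies that the $1$-jets at the origin of the
$\partial F/\partial t_i$ and the $\partial F/\partial z_j$ span the space of all
$1$-jets in $z$; this says that the four equations of $C_X$ have independent
differentials. So $C_X$ is the normalization of $\sO(\Delta)$, and
\[
c\,C_X=\operatorname{im}KS_\Sigma\subset C_\Sigma\subset C_X .
\]
Thus the image of $KS_\Sigma$ is an ideal of $C_X$. Since $\Sigma$ is smooth over
$\Lambda$, one of its derivatives $\partial F/\partial t_i$ is a unit. Hence
$\operatorname{im}KS_\Sigma=C_\Sigma=C_X$.

Reduce this modulo the maximal ideal of $\sO(S)$. We find that $\Sigma_s$ and $X_s$
have the same Tjurina number $\tau$, and that the Kodaira--Spencer map of
$\Sigma\to S$ at the closed point is an isomorphism. So $\Sigma\to S$ is
miniversal, and $\Sigma_s\cong X_s$ by \cite{Ar77}.

Finally, by Theorem \ref{SB} the resolved deformation $\Sigma\times_{\fG}\tG$ is
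pulled back by an $S$-morphism from $R$ to the Weyl group cover of $\Sigma\to S$.
Both covers are normal and connected, of degree $\#W$, so this is an isomorphism.
\end{proof}

This completes the proof of Theorem \ref{intro1}.

\begin{theorem}\label{bijection}
The assignment $X_s\mapsto\fu_X$ is a bijection from the isomorphism classes of
RDPs of the type of $G$ to the isomorphism classes of forms, modulo automorphisms
of the Dynkin diagram. Its inverse takes $\fu$ to any slice to the subregular orbit
in $\sN(\fu)$.
\end{theorem}

\begin{proof}
Changing the labelling of the exceptional curves permutes the divisors $D_\gamma$.
By Proposition \ref{formula} this twists $\fu_X$ by the corresponding automorphism
of $B$. So the assignment is well defined. Every form has a transverse deformation,
by Corollary \ref{transverse}, so by Proposition \ref{slice} the assignment is
surjective. Every slice in $\sN(\fu_X)$ extends to a slice in $\fG$, and so is
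isomorphic to $X_s$ by Theorem \ref{versal}. This gives the injectivity and the
description of the inverse.
\end{proof}

By Artin's list there is therefore just one form, except in the following cases.
\begin{center}
\begin{tabular}{lcccc}
 & $D_n$ & $E_6$ & $E_7$ & $E_8$\\
$\operatorname{char}k=2$ & $\lfloor n/2\rfloor$ & $2$ & $4$ & $5$\\
$\operatorname{char}k=3$ & $1$ & $2$ & $2$ & $3$\\
$\operatorname{char}k=5$ & $1$ & $1$ & $1$ & $2$
\end{tabular}
\end{center}

\section{The Lie algebra and the group}

It remains to locate the two classical forms in Artin's list. Let $X^0$ be the
weighted homogeneous RDP tabulated in \cite[\S4]{SB21}. In bad characteristic it is
the one with Artin's index $0$, whose Tjurina number is largest.

\begin{proposition}
$\fu_{X^0}\cong\fn$.
\end{proposition}

\begin{proof}
In \cite[\S4]{SB21} there is constructed a subscheme of the Weyl group cover of a
versal deformation of $X^0$ which is an affine space, with a linear projection to
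$\ft$, such that $D_\gamma$ cuts out the inverse image of the hyperplane
$\gamma=0$. Complete it at the origin. By Theorem \ref{exist} and Proposition
\ref{divisors}, the resulting resolved deformation has a classifying map to a
transverse $\fB$ with these root divisors. The pullback of $\fb\to\ft$ has the same
root divisors. Now apply Proposition \ref{formula} and Corollary \ref{unique}.
\end{proof}

\begin{remark}
By Theorem \ref{smooth} the closed fibre of the Weyl group cover is $\sN^T$. The
proof shows that its coordinate ring has a filtration whose associated graded ring
is $\overline{M_0}$. For $X^0$ this coordinate ring is $\overline{M_0}$ itself, and
by \cite[\S5]{SB21} it is $H^*(G/B,k)$. So for every RDP the ring of co-invariants
of the Weyl group cover degenerates to $H^*(G/B,k)$.
\end{remark}

Now let $H$ be a reductive group over $k$ with adjoint group $G$, simply connected
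derived group and smooth centre. Let $T_H$ be a maximal torus. We use the following
results of Steinberg \cite{St65}, \cite{St76}. The quotient $T_H/W$ is a product of
an affine space and a torus. The morphism $H\to T_H/W$ is flat. Its fibre through
the identity is the unipotent variety $\sU$, which is normal, and
$G\times^BU\to\sU$ is proper and birational. In our notation, $\sU=\sN(U)$.

\begin{corollary}\label{group}
For any slice $\Sigma$ in $H$ at a subregular unipotent element, $\Sigma\to T_H/W$
is a versal deformation of an RDP. This RDP has the smallest Tjurina number for its
type.
\end{corollary}

\begin{proof}
By Theorem \ref{bijection}, $U\cong\fu_X$ for some RDP $X_s$. So $\sU$ is the
closed fibre of the corresponding $\fG\to S$. Let $S_1$ be the first order
neighbourhood of the closed point in $S\otimes k$, and put $\fG_1=\fG\times_SS_1$.

The extensions of $\sU\to H$ to a morphism $\fG_1\to H$ form a torsor under a sum
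of copies of $\mathfrak h\otimes k[\sU]$. Since the centre is smooth, $\mathfrak h$
is an extension of $\fg$ by a trivial module. Since $G$ is adjoint and simply
laced, $\fg$ is the dual of the Weyl module with highest weight $\theta$. So
$\mathfrak h$ has a good filtration. Hence so has $\mathfrak h\otimes k[H]$, and it
has no higher cohomology \cite[II.4.13, II.4.20, II.4.21]{Ja03}. The Koszul
resolution of $k[\sU]$ by copies of $k[H]$ then gives
$H^1(G,\mathfrak h\otimes k[\sU])=0$.

So there is a $G$-equivariant extension $\fG_1\to H$. Its composite with
$H\to T_H/W$ is invariant, so it factors through $S_1$, because $k[\sU]^G=k$. By
flatness
\[
\fG_1\cong H\times_{T_H/W}S_1 .
\]
Pull the equations of $\Sigma$ back to $\fG_1$ and lift them to $\fG$. They define
a slice in $\fG$, which is miniversal by Theorem \ref{versal}. Its restriction to
$S_1$ is induced from $\Sigma\to T_H/W$. So the Kodaira--Spencer map of $\Sigma$ is
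surjective, and $\Sigma$ is versal.

The variety $\sU$ does not depend on the choice of $H$. Let $d$ be the least number
of generators of the $p$-primary part of the weight lattice modulo the root
lattice, where $p=\operatorname{char}k$. We can choose $H$ of rank $r+d$, and then
the Tjurina number of $X_s$ is at most $r+d$. In Artin's list only the last
singularity of each type satisfies this bound.
\end{proof}

In characteristic $2$ the unipotent singularities are thus $D_{2n}^{n-1}$,
$D_{2n+1}^{n-1}$, $E_6^1$, $E_7^3$ and $E_8^4$. In characteristic $3$ they are
$E_6^1$, $E_7^1$ and $E_8^2$, and in characteristic $5$ we get $E_8^1$. For $E_8$
this agrees with the result that \cite{GS21} obtains from del Pezzo surfaces.

\begin{thebibliography}{KNV11}

\bibitem[Ar74]{Ar74}
M.~Artin, \emph{Algebraic construction of Brieskorn's resolutions},
J. Algebra \textbf{29} (1974), 330--348.

\bibitem[Ar77]{Ar77}
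M.~Artin, \emph{Coverings of the rational double points in characteristic $p$},
in Complex analysis and algebraic geometry, Cambridge Univ. Press, 1977, 11--22.

\bibitem[BN15]{BN15}
D.~Ben-Zvi and D.~Nadler, \emph{Elliptic Springer theory},
Compositio Math. \textbf{151} (2015), 1568--1584.

\bibitem[Br70]{Br70}
E.~Brieskorn, \emph{Singular elements of semi-simple algebraic groups},
Actes du Congr\`es International des Math\'ematiciens (Nice, 1970), vol.~2, 279--284.

\bibitem[Bro93]{Bro93}
B.~Broer, \emph{Line bundles on the cotangent bundle of the flag variety},
Invent. Math. \textbf{113} (1993), 1--20.

\bibitem[CL14]{CL14}
Y.~Chen and N.~C.~Leung, \emph{ADE bundles over surfaces with ADE singularities},
Int. Math. Res. Not. (2014), no.~15, 4049--4084.

\bibitem[De]{De}
S.~K.~Devalapurkar, \emph{Chromatic aberrations of geometric Satake over the
regular locus}, arXiv:2303.09432.

\bibitem[FM02]{FM02}
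R.~Friedman and J.~W.~Morgan, \emph{Exceptional groups and del Pezzo surfaces},
Contemp. Math. \textbf{312} (2002), 101--116.

\bibitem[GS21]{GS21}
I.~Grojnowski and N.~I.~Shepherd-Barron, \emph{Del Pezzo surfaces as Springer
fibres for exceptional groups}, Proc. London Math. Soc. \textbf{122} (2021);
arXiv:1507.01872.

\bibitem[HS85]{HS85}
D.~F.~Holt and N.~Spaltenstein, \emph{Nilpotent orbits of exceptional Lie algebras
over algebraically closed fields of bad characteristic},
J. Austral. Math. Soc. Ser. A \textbf{38} (1985), 330--350.

\bibitem[Ja03]{Ja03}
J.~C.~Jantzen, \emph{Representations of algebraic groups}, 2nd ed.,
Amer. Math. Soc., 2003.

\bibitem[Ja04]{Ja04}
J.~C.~Jantzen, \emph{Nilpotent orbits in representation theory},
in Lie theory, Progr. Math. \textbf{228}, Birkh\"auser, 2004, 1--211.

\bibitem[KNV11]{KNV11}
S.~Khoroshkin, M.~Nazarov and E.~Vinberg, \emph{A generalized Harish-Chandra
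isomorphism}, Adv. Math. \textbf{226} (2011), 1168--1180.

\bibitem[Ko]{Ko}
J.~Kountouridis, \emph{Monodromy of rational singularities on surfaces in mixed
characteristic}, arXiv:2312.09175.

\bibitem[Ng10]{Ng10}
B.~C.~Ng\^o, \emph{Le lemme fondamental pour les alg\`ebres de Lie},
Publ. Math. IH\'ES \textbf{111} (2010), 1--169.

\bibitem[SB01]{SB01}
N.~I.~Shepherd-Barron, \emph{On simple groups and simple singularities},
Israel J. Math. \textbf{123} (2001), 179--188.

\bibitem[SB21]{SB21}
N.~I.~Shepherd-Barron, \emph{Weyl group covers for Brieskorn's resolutions in all
characteristics and the integral cohomology of $G/P$},
Michigan Math. J. \textbf{70} (2021); arXiv:1711.10439.

\bibitem[Sl80]{Sl80}
P.~Slodowy, \emph{Simple singularities and simple algebraic groups},
Lecture Notes in Math. \textbf{815}, Springer, 1980.

\bibitem[St65]{St65}
R.~Steinberg, \emph{Regular elements of semisimple algebraic groups},
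Publ. Math. IH\'ES \textbf{25} (1965), 49--80.

\bibitem[St76]{St76}
R.~Steinberg, \emph{On the desingularization of the unipotent variety},
Invent. Math. \textbf{36} (1976), 209--224.

\bibitem[Wi80]{Wi80}
K.~Wirthm\"uller, \emph{Singularities determined by their discriminant},
Math. Ann. \textbf{252} (1980), 237--245.

\end{thebibliography}
\end{document}
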